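\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\F{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\PP{{\mathbf P}}
\def\GG{{\mathbf G}}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title[The geometric Mordell conjecture for moduli of $K3$ surfaces]{The geometric Mordell conjecture for the moduli space of $K3$ surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over any complex function field there are only finitely many non-isotrivial $K3$ surfaces of geometric Picard number one whose genus exceeds an absolute constant. No condition is imposed on the singular fibres. More generally, for large $g$ we describe all infinite families of non-constant points of the moduli space $\F_g$ over a function field, outside finitely many explicit Noether-Lefschetz divisors.
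\end{abstract}

\maketitle

\section{Introduction}

The birational geometry of the moduli space $\F_g$ of primitively quasi-polarized $K3$ surfaces of genus $g$ governs the extent to which such surfaces can be written down with parameters. For small $g$ there is complete freedom. Mukai's constructions, beginning with \cite{Muk}, show that $\F_g$ is unirational for $g\leq 13$ and $g=16,18,20$. Farkas and Verra \cite{FV} reached genus $22$ by means of special cubic fourfolds, and Meng \cite{Me} recently settled genus $21$. In each of these genera one obtains uncountably many non-isotrivial $K3$ surfaces of geometric Picard number one over $\CC(t)$, hence over every \emph{function field} $K=\CC(B)$, where $B$ is a smooth projective variety of positive dimension.

At the other end, $\F_g$ is of general type for $g>62$ by the work of Gritsenko, Hulek and Sankaran \cite{GHS1}. The conjectures of Mordell, Bombieri and Lang then suggest that its points over a given function field should be scarce. Statements of this kind are known for hyperbolic varieties \cite{No} and for varieties finite over an abelian variety; see \cite{Xi} for a survey. The space $\F_g$ belongs to neither class, for it is simply connected \cite{GHS2} and contains unirational divisors \cite{HS}.

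Our purpose is to prove that, from some genus on, the abundance of families gives way to finiteness.

\begin{theorem}\label{main}
There is an effectively computable integer $g_0$ with the following property. Over any function field $K$ there exist, up to $K$-isomorphism, only finitely many non-isotrivial $K3$ surfaces of geometric Picard number one and genus at least $g_0$.
\end{theorem}

The integer $g_0$ does not depend on $K$, and neither the position nor the number of the singular fibres is prescribed. When the singular locus is fixed, finiteness questions for families of Hodge structures go back to Faltings \cite{Fa} and Deligne \cite{De}. In that setting Saito and Zucker \cite{SZ} classified the non-rigid families of $K3$ surfaces; see \cite{ELT}, \cite{FLTZ} for recent developments. Those results hold in every genus, whereas by \cite{FV} one must have $g_0>22$ in Theorem \ref{main}.

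For higher Picard number there is an obvious source of infinitely many families, namely the Kummer surfaces of $E_1\times E_2$, where the elliptic curve $E_1$ varies and $E_2$ is constant. More generally, $\F_g$ contains special surfaces parametrized by a product $Y_1\times Y_2$ of Shimura curves. We call them \emph{split surfaces}, and we call the images of the curves $Y_1\times\{y\}$ their \emph{rulings} (see Definition \ref{def:split}). In Section \ref{sec:periods} we define an explicit finite union $Z_g\subseteq \F_g$ of Noether-Lefschetz divisors, away from which nothing else happens.

\begin{theorem}\label{structure}
Let $g\geq g_0$ and let $B$ be a smooth projective variety. There are finitely many split surfaces such that, with finitely many exceptions, every non-constant rational map $B\dashrightarrow \F_g$ has its image either in $Z_g$ or in a ruling of one of these surfaces.
\end{theorem}

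In particular, the non-constant points of $\F_g$ over a function field are never Zariski dense. Outside $Z_g$, only finitely many of them have geometric Picard number $\not\equiv 2 \pmod 4$. The split surfaces are themselves Zariski dense in $\F_g$, so they cannot be absorbed into $Z_g$.

We now describe the two steps of the proof. Let $f\colon C\dashrightarrow \F_g$ be a non-constant map from a smooth projective curve of genus $q$, with image not contained in $Z_g$. Let $h(f)$ be the degree of the Hodge bundle on $C$, and let $\Delta_f\subseteq C$ be the set of points with non-trivial local monodromy. Arakelov's inequality reads $h(f)\leq 2q-2+|\Delta_f|$. In large genus we prove a strong inequality in the opposite direction.

\begin{theorem}\label{fibres}
There is an absolute constant $c$ such that, for $g\geq g_0$ and every $f$ as above,
$$|\Delta_f|\leq c\, g^{-1/42}\, h(f).$$
\end{theorem}

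This bounds $h(f)$ in terms of $q$ alone, so the maps in question form a bounded family. It remains to understand their deformations, along which $\Delta_f$ is free to move.

\begin{theorem}\label{rigid}
Let $g\geq g_0$, let $B$ and $M$ be irreducible varieties, and let $F\colon B\times M\dashrightarrow \F_g$ be a rational map whose image is not contained in $Z_g$. If $F$ factors through neither projection, then there is a split surface such that, for general $u\in M$, the map $F$ sends $B\times\{u\}$ into one of its rulings.
\end{theorem}

For Theorem \ref{fibres} we rescale the primitive cohomology lattice to covolume one and add up Kudla's Green functions \cite{Ku} over this lattice and its dual. By Poisson summation, the curvature of the sum is bounded independently of $g$. On the other hand, the monodromy acts trivially on a discriminant group of order $2g-2$. This forces one of the two lattices to have many short vectors near each point of $\Delta_f$, and the sum acquires a large logarithmic pole there. For Theorem \ref{rigid} we differentiate the period point along $M$. The self-intersections of the successive derivatives are sections of a negative line bundle with poles only along $\Delta_f$, and by Theorem \ref{fibres} there are too few poles for them to be non-zero.

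Several of these ideas have a history. Showing that the boundary is small compared with the Hodge bundle is the standard route to hyperbolicity in the presence of a deep level structure, due to Nadel \cite{Na} and developed by Brunebarbe \cite{Br}. Bakker and Tsimerman \cite{BT} treat orbifold points in the same spirit. Our Poisson identity is a case of the modularity of the Kudla-Millson theta series \cite{KM}, whose behaviour under degeneration was determined by Garc\'ia \cite{Ga} and by Engel, Greer and Tayou \cite{EGT}. The use of successive isotropic derivatives is borrowed from Calabi's work on minimal spheres \cite{Ca}.

We prove Theorems \ref{structure}--\ref{rigid} for a class of orthogonal modular varieties of large discriminant. It includes the period spaces of Hassett's special cubic fourfolds of discriminant $d\gg 0$. The value of $g_0$ given by the proof is very large. We do not know whether Theorem \ref{main} holds throughout the range where $\F_g$ is of general type, and we prove nothing over number fields.

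\section{Curves in $\F_g$ via period maps}\label{sec:periods}

Let $L$ be an integral lattice of signature $(2,n)$, where $n\geq 3$. Put $N:=n+2$ and $V:=L\otimes \RR$. We denote by $\DD$ a connected component of
$$\bigl\{[\omega]\in \PP(V_{\CC}): (\omega,\omega)=0,\ (\omega,\bar\omega)>0\bigr\}$$
and by $O^+(L)$ the group of isometries of $L$ preserving $\DD$. For an integer $\kappa\geq 1$, consider the subgroup
$$O_{\kappa}(L):=\bigl\{\gamma\in O^+(L): \kappa(\gamma-1)L^{\vee}\subseteq L\bigr\}.$$
Throughout the paper, $\Gamma\subseteq \pm O_{\kappa}(L)$ is a subgroup of finite index and $X:=\Gamma\backslash \DD$.

By the Torelli theorem, $\F_g$ is of this form, with $n=19$, $\Gamma=O_1(L)$ and $L^{\vee}/L\cong \ZZ/(2g-2)$. So is the period space of labelled cubic fourfolds of discriminant $d$ from \cite{H}, with $|\det L|=d$ and $\kappa=3$. Indeed, in that case $L=t^{\perp}$ inside a lattice $L_0$ of determinant $\pm 3$, and each element of $\Gamma$ comes, up to sign, from an isometry $\gamma$ of $L_0$ fixing $t$. Every $y\in L^{\vee}$ is the projection of some $x\in L_0^{\vee}$, and $3(\gamma-1)y=3(\gamma-1)x\in L$.

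\subsection{The exceptional divisors.}
For $z=[\omega]\in \DD$ and $v\in V$ we set
$$R_v(z):=\frac{2|(v,\omega)|^2}{(\omega,\bar\omega)},\qquad \|v\|_z^2:=2R_v(z)-(v,v).$$
Thus $\|\cdot\|_z$ is the Euclidean norm obtained by reversing the sign of the form on the negative definite space $z^{\perp}\subseteq V$. The bilinear form identifies $(V,\|\cdot\|_z)$ isometrically with its dual. Put
$$\epsilon:=|\det L|^{-\frac{1}{2N}},\qquad \eta:=\sqrt{2\kappa}\,\epsilon,\qquad \Lambda_1:=\epsilon L,\qquad \Lambda_2:=\epsilon^{-1}L^{\vee}.$$
The lattices $\Lambda_1$ and $\Lambda_2$ are dual to each other and have covolume $1$ for every norm $\|\cdot\|_z$. For $X=\F_g$ we have $\eta=\sqrt2\,(2g-2)^{-1/42}$.

\begin{definition}
Let $Z\subseteq X$ be the union of the images of the divisors $v^{\perp}\subseteq \DD$, where $v\in \Lambda_1\cup\Lambda_2$ and $-1\leq (v,v)<0$. For $X=\F_g$ we write $Z_g:=Z$.
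\end{definition}

These vectors form finitely many $\Gamma$-orbits, so $Z$ is a finite union of Noether-Lefschetz divisors. For a negative definite subspace $P\subseteq V$, define
$$\theta(P):=\sum_{i=1}^2\ \sum_{v\in \Lambda_i\cap P}e^{\pi(v,v)}.$$
A Euclidean lattice of rank at most $n$ with no non-zero vector of length $\leq 1$ has at most $(2k+3)^n$ vectors of length $<k+1$. Therefore
\begin{equation}\label{theta0}
\theta(z^{\perp})\leq \theta_0:=2\sum_{k\geq 0}(2k+3)^ne^{-\pi k^2}\qquad\text{if $z$ does not lie over $Z$.}
\end{equation}
In the other direction, Poisson summation shows that every Euclidean lattice $\Lambda$ of rank $r$ satisfies
\begin{equation}\label{gauss}
\sum_{v\in \Lambda}e^{-\pi s\|v\|^2}\geq \frac{s^{-r/2}}{\covol(\Lambda)}\qquad (s>0).
\end{equation}

The hypothesis on $\Gamma$ is exploited through the following observation.

\begin{lemma}\label{covol}
Let $1\neq\gamma\in O_{\kappa}(L)$, let $P:=(\gamma-1)V$ and let $r:=\dim P$. For every $z\in \DD$,
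$$\covol_z(\Lambda_1\cap P)=\covol_z(\Lambda_2\cap P^{\perp})\leq \bigl(\kappa\epsilon^2\|\gamma-1\|_z\bigr)^{r/2},$$
where $\|\gamma-1\|_z$ is the operator norm. If $\gamma$ fixes $z$ and $\eta\leq 1$, then $\theta(z^{\perp})\geq \eta^{-1}$.
\end{lemma}

\begin{proof}
Put $\rho:=\covol_z(\Lambda_1\cap P)$. The lattice $\Lambda_2/(\Lambda_2\cap P^{\perp})$, with the quotient norm, is dual to $\Lambda_1\cap P$. It thus has covolume $\rho^{-1}$, which gives the equality. Since $P^{\perp}=\ker(\gamma-1)$, the map $\kappa\epsilon^2(\gamma-1)$ embeds this quotient into $\Lambda_1\cap P$. Hence $\rho\leq (\kappa\epsilon^2\|\gamma-1\|_z)^r\rho^{-1}$.

If $\gamma$ fixes $z=[\omega]$, then it preserves $\|\cdot\|_z$. So $\|\gamma-1\|_z\leq 2$ and $\rho\leq \eta^r\leq\eta$. When $\gamma\omega=\omega$, we have $P\subseteq z^{\perp}$. Otherwise $\omega\in P_{\CC}$ and $P^{\perp}\subseteq z^{\perp}$. In both cases (\ref{gauss}) gives $\theta(z^{\perp})\geq \rho^{-1}$.
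\end{proof}

From now on we assume $\eta\leq 1/(2\theta_0)$. By (\ref{theta0}) and Lemma \ref{covol}, the map $\DD\to X$ is then an unramified covering over $X\setminus Z$.

\subsection{Heights and singular fibres.}
We write $dd^c:=\frac{i}{2\pi}\partial\bar\partial$. The invariant K\"ahler form
$$\Omega:=-dd^c\log(\omega,\bar\omega)$$
is the Chern form of the Hodge bundle $\lambda$, which extends to an ample $\QQ$-line bundle on the Baily-Borel compactification $\overline X$.

We call a rational map to $X$ \emph{admissible} if it is non-constant and its image is not contained in $Z$. Let $f\colon C\dashrightarrow X$ be admissible, with $C$ a smooth projective curve of genus $q$. On $C^{\circ}:=f^{-1}(X\setminus Z)$ it lifts to a multivalued period map $[\omega]$ with values in $\DD$. Let $\Delta_f$ be the set of points of $C\setminus C^{\circ}$ whose local monodromy acts non-trivially on $\DD$. The period map extends holomorphically over the other points, because $\DD$ is a bounded convex domain. The Hodge metric has logarithmic growth \cite{Mum}, \cite{Sch}, so the degree of $\lambda$ on $C$ equals
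$$h(f):=\int_{C^{\circ}}f^*\Omega.$$
The Ahlfors-Schwarz lemma on $C\setminus \Delta_f$ gives Arakelov's inequality
\begin{equation}\label{arakelov}
0<h(f)\leq 2q-2+|\Delta_f|.
\end{equation}

\subsection{Monodromy and split surfaces.}\label{sec:mon}
A point $z=[\omega]\in \DD$ defines a Hodge structure on $L_{\QQ}$. Let $T\subseteq L_{\QQ}$ be its transcendental part, $E$ the endomorphism algebra of $T$, and $\GG$ the Hodge group. By Zarhin \cite{Za}, $E$ is a field and there are two cases:
\begin{itemize}
\item $E=E_0$ is totally real and $\GG=\mathrm{Res}_{E/\QQ}\,SO(T)$;
\item $E$ is a CM field with maximal real subfield $E_0$, and $\GG=\mathrm{Res}_{E_0/\QQ}\,U(T)$.
\end{itemize}
The space $T_{\RR}$ is the orthogonal sum of the eigenspaces of $E_0$. We denote by $T_{\sigma}$ the one whose complexification contains $\omega$. In the CM case, $\omega$ lies in an eigenspace of $E$, and this eigenspace is isotropic.

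Now let $W\to X\setminus Z$ be a non-constant morphism from a smooth connected variety. A finite \'etale cover of $W$ carries a polarized integral variation of Hodge structure. Let $z$ be the period of a Hodge generic point, for instance a very general one. Then the period map takes values in the orbit $\GG(\RR)^+z$. By Andr\'e \cite{An}, the identity component $\mathbf M$ of the Zariski closure of the monodromy is a normal $\QQ$-subgroup of the derived group of $\GG$. It is non-trivial, since bounded holomorphic functions on an algebraic variety are constant.

\begin{lemma}\label{algebraic}
In this situation $\{v\in V:(v,\omega)\equiv 0\}=T_{\sigma}^{\perp}$. In particular, this subspace is defined over a number field.
\end{lemma}

\begin{proof}
The subspace in question contains $T_{\sigma}^{\perp}$, is negative definite, and is invariant under $\mathbf M$. The image of $\mathbf M(\RR)^+$ in $GL(T_{\sigma})$ is a connected normal subgroup of a semisimple group $SO(2,k)^+$ or $SU(1,k)$. It is non-trivial, because $\mathbf M$ is defined over $\QQ$ and the eigenspaces of $E_0$ are Galois conjugate. Such a group has no compact factor and no non-zero fixed vector in $T_{\sigma}$. It therefore preserves no non-zero definite subspace of $T_{\sigma}$.
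\end{proof}

Suppose that $E$ is totally real, that $\dim_E T=4$, and that $\GG$ is an almost direct product $\GG_1\cdot \GG_2$ of two non-trivial connected $\QQ$-groups. Each $\GG_i(\RR)$ then has a single non-compact factor, isomorphic to $SL_2(\RR)$. The orbit $\GG(\RR)^+z$ is a product $\HH\times\HH$ of upper half-planes, open in the quadric surface $\PP^1\times\PP^1\subseteq \PP(T_{\sigma,\CC})$. Set $Y_i:=(\Gamma\cap \GG_i(\RR))\backslash\HH$.

\begin{definition}\label{def:split}
The resulting morphism $Y_1\times Y_2\to X$ is called a \emph{split surface}. The images of the curves $Y_1\times\{y\}$ are its \emph{rulings}.
\end{definition}

\begin{remark}
The group $\GG_1$ has no non-zero invariants in $T$, so a very general point of any ruling has transcendental part $T$. For $X=\F_g$ its Picard number is thus $22-4[E:\QQ]$. Every sum of two hyperbolic planes in $L_{\QQ}$ gives a split surface of $\F_g$, and these are dense. If a split surface is not contained in $Z_g$, then its rulings give infinitely many admissible maps from $Y_1$. So the exceptions in Theorem \ref{structure} do occur.
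\end{remark}

\section{Counting singular fibres with theta functions}

Consider the exponential integral $\beta(x):=\int_1^{\infty}e^{-xs}\frac{ds}{s}$. It satisfies $\beta(x)=-\log x+O(1)$ as $x\to 0$, and
\begin{equation}\label{beta}
(\log 2)\,e^{-2x}\leq \beta(x)\leq e^{-x}\log\bigl(1+x^{-1}\bigr).
\end{equation}
Following Kudla \cite{Ku}, we attach to $0\neq v\in V$ the positive function
$$\xi_v:=e^{\pi(v,v)}\beta(2\pi R_v)$$
on $\DD$. Since $dd^c\log R_v=\Omega+[v^{\perp}]$, the chain rule gives
\begin{equation}\label{green}
dd^c\xi_v=\varphi_v-e^{\pi(v,v)}[v^{\perp}],\qquad\text{where }\
\varphi_v:=e^{-\pi\|v\|_z^2}\Bigl(\frac{i\,\partial R_v\wedge\bar\partial R_v}{R_v}-\Omega\Bigr).
\end{equation}
This is the Kudla-Millson form. We also put $\varphi_0:=-\Omega$.

\begin{lemma}\label{poisson}
The forms $\varphi_v$ are smooth on $\DD$, and $\sum_{v\in \Lambda_1}\varphi_v+\sum_{v\in\Lambda_2}\varphi_v=0$.
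\end{lemma}

\begin{proof}
Fix $z=[\omega]$ with $(\omega,\bar\omega)=2$. A tangent vector at $z$ is represented by a curve $\omega+t(a+ib)+O(t^2)$, with $a,b\in z^{\perp}$. Along this curve, at $t=0$,
$$\Omega=\frac{i}{4\pi}\bigl(\|a\|_z^2+\|b\|_z^2\bigr)dt\wedge d\bar t,\qquad
\frac{\partial R_v\wedge\bar\partial R_v}{R_v}=\bigl((v,a)^2+(v,b)^2\bigr)dt\wedge d\bar t.$$
Hence $\varphi_v$ extends smoothly across $v^{\perp}$, with value
$$\frac{i}{4\pi}\Bigl(4\pi(v,a)^2-\|a\|_z^2+4\pi(v,b)^2-\|b\|_z^2\Bigr)e^{-\pi\|v\|_z^2}\,dt\wedge d\bar t.$$
The Fourier transform on $\RR$ fixes $e^{-\pi x^2}$ and changes the sign of $(4\pi x^2-1)e^{-\pi x^2}$. So the Fourier transform on $V$ with kernel $e^{2\pi i(v,w)}$ changes the sign of the displayed function of $v$. The identity is now Poisson summation for the dual lattices $\Lambda_1$ and $\Lambda_2$.
\end{proof}

Let $f\colon C\dashrightarrow X$ be admissible. We pull everything back to the universal cover of $C^{\circ}$, set $V_f:=\{v\in V:(v,\omega)\equiv 0\}$, and define
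$$\Xi:=\sum_{i=1}^2\ \sum_{v\in \Lambda_i\setminus V_f}\xi_v.$$
This sum of positive terms is monodromy invariant, so it is a function on $C^{\circ}$.

\begin{proposition}\label{curvature}
The function $\Xi$ is locally integrable on $C^{\circ}$, and $dd^c\,\Xi\leq \theta_0\, f^*\Omega$.
\end{proposition}

\begin{proof}
Work on a small closed disc $D\subseteq C^{\circ}$ with a holomorphic lift $\omega$, and fix a norm $|\cdot|$ on $V$. The map $v\mapsto (v,\omega)$ embeds $V/V_f$ into the space of holomorphic functions near $D$. By compactness, $\int_D\bigl|\log|(v,\omega)|\bigr|$ is bounded on the unit sphere of $V/V_f$. By Lemma \ref{algebraic} and Liouville's inequality, the distance from $v\in\Lambda_i\setminus V_f$ to $V_f$ is at least a constant times a fixed negative power of $|v|$. Using (\ref{beta}), we obtain
$$\int_D\xi_v=O\bigl(e^{-\delta|v|^2}\log(2+|v|)\bigr)$$
for some $\delta>0$. Thus the series converges in $L^1(D)$.

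For $v\in V_f$, the form $\varphi_v$ restricts on the curve to $-e^{\pi(v,v)}f^*\Omega$. Therefore (\ref{green}) and Lemma \ref{poisson} give
$$dd^c\,\Xi\leq \sum_{i=1}^2\ \sum_{v\in\Lambda_i\setminus V_f}\varphi_v=\theta(V_f)\,f^*\Omega.$$
Finally, $\theta(V_f)\leq\theta_0$ by (\ref{theta0}).
\end{proof}

Below, $c_1,c_2,c_3$ denote effectively computable positive constants depending only on $n$.

\begin{proposition}\label{pole}
Let $t$ be a local coordinate at a point of $\Delta_f$. Then, as $t\to 0$,
$$\Xi\geq c_1\eta^{-1}\log|t|^{-2}-O(1).$$
\end{proposition}

\begin{proof}
After a change of sign, the local monodromy is represented by some $1\neq\gamma\in O_{\kappa}(L)$. By Borel's lemma \cite[Lemma 4.5]{Sch}, its eigenvalues are roots of unity. They have degree at most $N$ over $\QQ$, so $\gamma^m$ is unipotent for an integer $m\geq 1$ depending only on $n$.

Suppose first that $\gamma^m=1$. After the substitution $t=s^m$, the period map becomes single-valued and extends over $s=0$. Its value $z_0$ there is fixed by $\gamma$. For $v\in z_0^{\perp}\setminus V_f$ we have $R_v=O(|s|^2)$, hence
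$$\xi_v\geq \frac{1}{m}e^{\pi(v,v)}\log|t|^{-2}-O(1).$$
By Lemma \ref{covol}, the sum of $e^{\pi(v,v)}$ over all such vectors of $\Lambda_1$ and $\Lambda_2$ is
$$\theta(z_0^{\perp})-\theta(V_f)\geq \eta^{-1}-\theta_0\geq (2\eta)^{-1}.$$
Keeping finitely many of them, we get $\Xi\geq (3m\eta)^{-1}\log|t|^{-2}-O(1)$.

Suppose now that $\mu:=\gamma^m\neq 1$. Rescale $t$ so that the period map is defined for $0<|t|<1$, write $t=e^{2\pi i\tau}$, and let $z=z(\tau)$ be the period point. By the Schwarz lemma, the distance between $z$ and $\mu z=z(\tau+m)$ is $O(1/\mathrm{Im}\,\tau)$. The singular values of $\mu$ for the norm $\|\cdot\|_z$ are therefore $e^{\pm a_1},e^{\pm a_2},1,\ldots,1$, with $a_i=O(1/\mathrm{Im}\,\tau)$. The implied constants depend only on $n$. Let $\mu^*$ be the adjoint for this norm. Since $\mathrm{tr}\,\mu=N$, we find
$$\|\mu-1\|_z^2\leq \mathrm{tr}\bigl((\mu-1)^*(\mu-1)\bigr)=\mathrm{tr}(\mu^*\mu)-N=4\sinh^2a_1+4\sinh^2a_2.$$
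Thus $\|\mu-1\|_z\leq c_2/\log|t|^{-2}$ for small $t$.

The space $P:=(\mu-1)V$ is the image of the non-zero skew operator $\log\mu$, so $\dim P\geq 2$. For small $t$, Lemma \ref{covol} yields
$$\covol_z(\Lambda_1\cap P)\leq \frac{c_2\,\eta^2}{\log|t|^{-2}}.$$
By (\ref{beta}) and the inequality $R_v\leq\|v\|_z^2$, we have $\xi_v\geq(\log 2)e^{-3\pi\|v\|_z^2}$. Summing over $(\Lambda_1\cap P)\setminus V_f$ and using (\ref{gauss}), we get
$$\Xi\geq (\log 2)\Bigl(3^{-N/2}c_2^{-1}\eta^{-2}\log|t|^{-2}-\theta_0\Bigr).$$
Since $\eta\leq 1$, this finishes the proof.
\end{proof}

\noindent\emph{Proof of Theorem \ref{fibres}.} We view $f^*\Omega$ as a finite measure on $C$. Near a point $p\in C\setminus C^{\circ}$, choose a subharmonic potential $\psi$ for it. By Proposition \ref{curvature}, the function $\theta_0\psi-\Xi$ agrees almost everywhere with a subharmonic function on a punctured neighbourhood of $p$. It is bounded above, because $\Xi\geq0$, so it extends subharmonically over $p$. If $p\in\Delta_f$, then its $dd^c$ has mass at least $c_1\eta^{-1}$ at $p$, by Proposition \ref{pole}.

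Consequently $\Xi$ is integrable on $C$, and $\theta_0f^*\Omega-dd^c\,\Xi$ is a positive measure on $C$. Its total mass is $\theta_0h(f)$, and its mass at each point of $\Delta_f$ is at least $c_1\eta^{-1}$. With $c_3:=\theta_0/c_1$, we conclude that
\begin{equation}\label{key}
|\Delta_f|\leq c_3\,\eta\, h(f).
\end{equation}
For $X=\F_g$ this is the required inequality. \hfill $\Box$

\section{From deformations of curves to split surfaces}

In this section we assume in addition that $c_3\eta<2/(n+1)$. For fixed $n$ and $\kappa$, our two assumptions on $\eta$ hold as soon as $|\det L|$ exceeds an effectively computable bound. For $X=\F_g$ this defines $g_0$. By (\ref{arakelov}) and (\ref{key}), every admissible map $f$ from a curve of genus $q$ satisfies
\begin{equation}\label{bounds}
\frac{n+1}{2}\,|\Delta_f|<h(f)\leq 4q-4.
\end{equation}
The first inequality will be used in the following form.

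\begin{lemma}\label{vanishing}
Let $f\colon C\dashrightarrow X$ be admissible and let $1\leq j\leq (n+1)/2$. There is no function $\phi\geq 0$ on $C\setminus\Delta_f$, not identically zero, with the following two properties:
\begin{enumerate}
\item[(a)] $\log\phi$ is subharmonic and $dd^c\log\phi\geq f^*\Omega$;
\item[(b)] in a local coordinate $x$ at each point of $\Delta_f$, one has $\phi=O(|x|^{-2j-2\delta})$ for every $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log\phi+(j+\delta)\log|x|^2$ would extend subharmonically over $x=0$. Thus $dd^c\log\phi\geq f^*\Omega-(j+\delta)[\Delta_f]$ on $C$. Integrating and letting $\delta\to0$ gives $h(f)\leq j|\Delta_f|$, which contradicts (\ref{bounds}).
\end{proof}

\begin{proposition}\label{isotropic}
Let $C$ and $U$ be smooth projective curves, and let $F\colon C\times U\dashrightarrow X$ be a rational map whose restriction $f_u$ to a general curve $C\times\{u\}$ is admissible. Let $\omega$ be a local lift of the period map, and let $\partial$ denote differentiation with respect to a local coordinate on $U$.
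\begin{enumerate}
\item[(i)] One has $(\partial^a\omega,\partial^b\omega)=0$ for all $a,b\geq0$. That is, along each curve $\{t\}\times U$ the values of $\omega$ span an isotropic subspace of $V_{\CC}$.
\item[(ii)] If all values of $\omega$ lie in a single isotropic subspace, then $f_u$ is independent of $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
By analytic continuation, we may replace $U$ by a small disc around a general point, with coordinate $u$. Then $F$ is a holomorphic map to $X\setminus Z$ away from finitely many disjoint graphs over $U$. The period map extends across those graphs whose local monodromy is trivial. The remaining graphs cut out $\Delta_{f_u}$ on $C\times\{u\}$. Each of them has a local equation $x:=t-t_0(u)$, where $t$ is a coordinate on $C$.

(i) Put $p_{a,b}:=(\partial^a\omega,\partial^b\omega)$. Suppose these functions do not all vanish, and let $k\geq1$ be the least value of $a+b$ for which $p_{a,b}\not\equiv 0$. Differentiating the relations with $a+b=k-1$ gives $p_{a,k-a}=(-1)^ap_{0,k}$. By symmetry, $k=2j$ is even. The Gram matrix of $\omega,\partial\omega,\ldots,\partial^k\omega$ is anti-triangular with non-zero anti-diagonal. Hence $k+1\leq N$, that is, $j\leq(n+1)/2$.

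By the minimality of $k$, the function
$$\phi:=\frac{|p_{j,j}|}{(\omega,\bar\omega)}$$
is unchanged when $\omega$ is multiplied by a holomorphic unit. It is also monodromy invariant. For general $u$ it thus restricts to a non-zero function on $C\setminus\Delta_{f_u}$. This restriction satisfies condition (a) of Lemma \ref{vanishing}, because $p_{j,j}$ is holomorphic.

To check (b), substitute $x=s^m$, so that the local monodromy becomes unipotent, with logarithm $\mathfrak n$. By the nilpotent orbit theorem \cite{Sch}, we may take
$$\omega=\exp\Bigl(\frac{\log s}{2\pi i}\,\mathfrak n\Bigr)\psi_0(s,u),$$
with $\psi_0$ holomorphic and nowhere zero. By Schmid's norm estimates, $(\omega,\bar\omega)^{-1}$ is bounded by a power of $\log|s|^{-1}$. In the coordinates $(s,u)$ we have
$$x\,\partial=x\frac{\partial}{\partial u}-\frac{t_0'(u)}{m}\,s\frac{\partial}{\partial s}.$$
By induction, $x^j\partial^j\omega=\exp\bigl(\frac{\log s}{2\pi i}\mathfrak n\bigr)\psi_j$ with $\psi_j$ holomorphic. The exponential is an isometry, so $x^{2j}p_{j,j}=(\psi_j,\psi_j)$ is bounded. This proves (b), and contradicts Lemma \ref{vanishing}.

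(ii) Let $I$ be the isotropic subspace, and let $z=[\omega]$ be a period point. Since $I\cap\bar\omega^{\perp}\subseteq z^{\perp}_{\CC}$, the Hermitian form $(v,\bar w)$ has signature $(1,\dim I-1)$ on $I$. So the period map takes values in a unit ball, on which $\Omega=-dd^c\log(1-|w|^2)$. Let $\phi$ be the squared length of $dF(\partial)$ for the metric $\Omega$. Writing $\zeta:=\partial w$, we have, up to a constant factor,
$$\phi=\frac{|\zeta|^2}{1-|w|^2}+\frac{|\bar w\cdot\zeta|^2}{(1-|w|^2)^2}.$$
Suppose that $\phi\not\equiv0$, and restrict it to a general curve $C\times\{u\}$. Given a point where $\zeta\neq0$, we may assume by homogeneity that $w=0$ there. The function $\log\phi-\log|\zeta|^2+\log(1-|w|^2)$ is non-negative and vanishes at this point, so its Laplacian there is non-negative. As $\zeta$ is holomorphic, condition (a) follows.

The period map is defined on a disc in the $u$-direction whose radius is at least a constant times $|x|$. The Schwarz lemma therefore gives $\phi=O(|x|^{-2})$. This contradicts Lemma \ref{vanishing} with $j=1$.
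\end{proof}

\noindent\emph{Proof of Theorem \ref{rigid}.} Let $W\subseteq B\times M$ be a smooth dense open set on which $F$ is a morphism to $X\setminus Z$. Choose a very general point $(b,u)\in W$, and let $T$, $E$, $\GG$ be as in \S\ref{sec:mon}. The differential $dF$ vanishes on neither $T_bB$ nor $T_uM$. Take any vectors $\alpha\in T_bB$ and $\alpha'\in T_uM$ not killed by $dF$. Choose irreducible curves through $b$ and $u$, smooth at these points and tangent to these vectors, and let $C$ and $U$ be their smooth projective models. Proposition \ref{isotropic} applies to $C\times U$, with the factors in either order.

If $E$ were a CM field, all periods would lie in one isotropic eigenspace, contrary to part (ii). So $E$ is totally real. Moreover $\dim_ET\geq3$, since the derived group of $\GG$ is non-trivial. Thus $\GG$ acts irreducibly on $T_{\sigma,\CC}$.

By part (i), the periods along $\{b\}\times U$ span an isotropic, hence proper, subspace of $T_{\sigma,\CC}$. It is invariant under the connected algebraic monodromy group of this curve. Since $(b,u)$ is Hodge generic, that group is a non-trivial normal $\QQ$-subgroup of $\GG$, and it cannot be all of $\GG$. Hence $\GG=\mathrm{Res}_{E/\QQ}SO(T)$ is not almost $\QQ$-simple. This forces $\dim_ET=4$ and $\GG=\GG_1\cdot\GG_2$, as in Definition \ref{def:split}.

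The period map of $W$ therefore has the form $(\tau_1,\tau_2)$, with values in $\HH\times\HH\subseteq\PP^1\times\PP^1$. A curve in this quadric with isotropic span is contained in a line. So the product $d\tau_1\cdot d\tau_2$ vanishes on $\alpha'$, and likewise on $\alpha$. Varying these vectors and the point $(b,u)$, we see that one of the functions $\tau_i$ is locally constant in the direction of $B$, and one is locally constant in the direction of $M$.

If it were the same function in both cases, all periods would lie on one line, again contrary to part (ii). After renumbering, $\tau_2$ is locally constant in the direction of $B$. Thus $B\times\{u\}$ is mapped into a ruling, for every $u$ in the projection of $W$. \hfill $\Box$

\vskip 5pt

\noindent\emph{Proof of Theorem \ref{structure}.} Embed $\overline X$ in $\PP^{\ell}$ by a multiple $k\lambda$, and fix a very ample divisor $A$ on $B$. Let $q$ be the genus of a smooth curve section of $(B,A)$. Given an admissible map $f\colon B\dashrightarrow X$, a general curve section $C$ avoids the indeterminacy locus of $B\dashrightarrow\overline X$, and $f|_C$ is admissible. By (\ref{bounds}), the pull-back $D$ of a general hyperplane has $A$-degree at most $e:=k(4q-4)$.

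Each prime divisor of degree $e'$ on $B$ lies on a hypersurface of degree $e'$ not containing $B$, namely a general cone over it. So $eA-D$ is linearly equivalent to an effective divisor, and $f$ is defined by $\ell+1$ sections of $eA$. All admissible maps are thus parametrized by one locally closed subset of $H^0(B,eA)^{\ell+1}$.

Let $M$ be an irreducible locally closed subvariety of this parameter space. The evaluation map $B\times M\dashrightarrow X$ does not factor through $M$. If it factors through $B$, then a dense open subset of $M$ parametrizes a single map. Otherwise, by Theorem \ref{rigid}, a dense open subset of $M$ parametrizes maps into the rulings of a single split surface. Noetherian induction completes the proof. \hfill $\Box$

\vskip 5pt

The proofs of Theorems \ref{structure} and \ref{rigid} are valid for every $X$ satisfying our assumptions on $\eta$. For the last step we return to $X=\F_g$.

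\vskip 5pt

\noindent\emph{Proof of Theorem \ref{main}.} Write $K=\CC(B)$. A non-isotrivial $K3$ surface over $K$ of geometric Picard number one and genus $g\geq g_0$ defines a non-constant map $f\colon B\dashrightarrow\F_g$ whose image lies in no Noether-Lefschetz divisor. The surface has no non-trivial automorphisms over $\overline K$, see \cite[Corollary 15.2.12]{Hu}, so it is determined by $f$ up to $K$-isomorphism. The image of $f$ lies neither in $Z_g$ nor in a split surface. By Theorem \ref{structure}, there are finitely many such surfaces for each $g\geq g_0$.

Suppose that such a map $f_g$ exists for infinitely many $g$. Choose a very general curve section $C$ of $B$, of genus $q$. Then every restriction $f_g|_C$ is non-constant and has generic Picard number one. By (\ref{key}) and (\ref{bounds}), the set $\Delta_{f_g|_C}$ is empty for large $g$. As $-1\notin O_1(L)$ for $g>2$, we obtain a polarized integral variation of Hodge structure of rank $21$ on the fixed curve $C$, with monodromy in $O_1(L)$.

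By Deligne's theorem \cite{De}, only finitely many rational representations of $\pi_1(C)$ of given rank underlie such variations. So one representation $\varrho$ occurs for infinitely many $g$. It is semisimple. It has no non-zero invariants, for these would form a constant sub-Hodge structure, whereas the variation is non-constant and its very general fibre is irreducible.

The image of the augmentation ideal in the semisimple algebra $\varrho(\QQ[\pi_1(C)])$ is generated by a central idempotent. The kernel of this idempotent consists of invariants, so it is the identity. Clearing denominators, we find integers $a_i$ and $a\neq0$ and elements $\gamma_i\in\pi_1(C)$, all independent of $g$, such that
$$\sum_i a_i\bigl(\varrho(\gamma_i)-1\bigr)=a\cdot\mathrm{id}.$$
Each $\varrho(\gamma_i)-1$ maps $L^{\vee}$ into $L$. Hence $a$ annihilates $L^{\vee}/L\cong\ZZ/(2g-2)$ for infinitely many $g$, which is absurd. \hfill $\Box$

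\begin{remark}
For fixed $g\geq g_0$, the number of surfaces of genus $g$ in Theorem \ref{main} over the function field of a curve is bounded in terms of the genus $q$ of that curve. Indeed, by (\ref{bounds}) there are none for $q\leq1$. For $q\geq2$, the admissible maps are parametrized by a scheme of finite type over a fine moduli space of curves with level structure. By Theorem \ref{rigid}, a map of generic Picard number one is an isolated point of its fibre, and the number of isolated points in the fibres of a morphism of finite type is bounded.
\end{remark}

\end{document}
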